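\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}
\usepackage{thm-restate}
\usepackage[nameinlink,noabbrev,capitalize]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\KL}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\subset}{\subseteq}

\title{Longer Arithmetic Progressions in Sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Green proved in 2002 that the sumset of two subsets of $[N]$ of fixed positive density contains an arithmetic progression of length $\exp(c\sqrt{\log N})$, where $c>0$ depends on the density. We show that this bound is not sharp: for every fixed density, $c$ can be replaced by a quantity tending to infinity with $N$. The proof has two main ingredients: (1) a polynomial bound on the number of large Fourier coefficients of a measure on a torus that does not concentrate near subtori, and (2) a comparison between convolution with such a measure and Gaussian noise.
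\end{abstract}

\section{Introduction}

Sumsets of dense sets have much more structure than the sets themselves. Bourgain \cite{Bou} showed that if $A,B\subset[N]$ have density at least a fixed $\alpha>0$, then $A+B$ contains an arithmetic progression of length $\exp(c_\alpha(\log N)^{1/3})$. Green \cite{Gre} improved this to $\exp(c_\alpha\sqrt{\log N})$. Sanders \cite{San} gave another proof, and Croot, {\L}aba and Sisask \cite{CLS} improved the dependence of $c_\alpha$ on $\alpha$.

In the other direction, the niveau sets of Ruzsa \cite{Ruz} show that one cannot guarantee length $\exp((\log N)^{2/3+\eps})$. A similar gap between Fourier analytic lower bounds and niveau sets, in the model setting $\F_2^n$, motivates the recent work of Jaber and Kumar \cite{JK}. Here we return to the integers, where the first thing to decide is the following.

\begin{question}\label{q}
Is there a fixed density at which Green's bound is sharp, up to the value of the constant?
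\end{question}

Our main result says that there is not.

\begin{restatable}{theorem}{main}\label{thm:main}
For all $\alpha,C>0$ and all sufficiently large $N$, if $A,B\subset[N]$ have size at least $\alpha N$, then $A+B$ contains an arithmetic progression of length at least $\exp(C\sqrt{\log N})$.
\end{restatable}

As far as we know, this is the first improvement in the order of magnitude at fixed density since \cite{Gre}. The proof uses compactness and gives no explicit rate. In particular, it does not improve the exponent $1/2$.

The earlier arguments control about $\ell$ frequencies in order to cover all but an $e^{-\ell}$ fraction of a Bohr set. This gives progressions of length $\min(e^\ell,N^{c/\ell})$, which explains the square root. We show that $o(\ell)$ frequencies suffice. The statement is cleanest on a torus, whose dimension is unrestricted.

\begin{restatable}{theorem}{torus}\label{thm:torus}
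For all $\alpha,\eps>0$ there are $\eta,\ell_0>0$ such that the following holds for $\ell\ge\ell_0$. Let $f,g\colon\T^D\to[0,1]$ be continuous with means at least $\alpha$. Suppose that the average of $f$ on every coset of every subtorus of codimension at most $\eps\ell$ is at most $\E f+\alpha^3/10^4$. Then the set of $s$ with $\E_x f(x)g(x+s)<\eta$ has measure less than $e^{-\ell}$.
\end{restatable}

Call a probability measure $\mu$ on $\T^D$ \emph{$K$-spread} if, for every subtorus $V$, the image of $\mu$ in $\T^D/V$ has density at most $2^{K\operatorname{codim}V}$. Let $\Spec_\theta(\mu)=\{\gamma\in\Z^D:|\hat\mu(\gamma)|\ge\theta\}$. Parseval's identity bounds the size of this set by an exponential in $D$. A step in the proof of \Cref{thm:torus} is that the truth is polynomial.

\begin{restatable}{theorem}{spectrum}\label{thm:spec}
If $\mu$ is a $K$-spread measure on $\T^D$, then $|\Spec_\theta(\mu)|\le(D+2)^{O_{K,\theta}(1)}$.
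\end{restatable}

\subsection{Related Work}

\subsubsection{Almost-periodicity}
\Cref{thm:torus} has the shape of the results of Kelley and Meka \cite{KM}: a function without density increments has well-behaved convolutions. Those results, and recent almost-periodicity theorems \cite{Fei,HKL}, approximate a convolution and optimize the dependence on $\alpha$. We ask only for positivity, and gain in the dependence on $\ell$. The passage from $\Z_N$ to a torus uses the Fourier sampling of \cite{CLS}.

\subsubsection{Large spectra and Gaussian comparison}
Chang \cite{Cha} bounded the dimension of the large spectrum, and Bateman and Katz \cite{BK} and Bloom \cite{Blo} found low-dimensional pieces of it using additive energies. The proof of \Cref{thm:spec} finds such a piece at every scale. It relies on a theorem of Cohen and Zakharov \cite{CZ}, which we move to $\Z^D$ by reduction modulo $2$, in the manner of \cite{GMT}. Our Gaussian comparison is in the spirit of the invariance principle \cite{MOO}, but here no product structure is given in advance. Removing correlations by conditioning on a few variables is a standard device; see \cite{RT}. \Cref{lem:message} is related to common information \cite{GK} and to the link between threshold rank and small-set expansion \cite{ABS}.

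\subsection{Open Questions}
The main problem is still to find the correct exponent between $1/2$ and $2/3$. Any explicit rate in \Cref{thm:main} would be of interest. One may also ask whether the exponent in \Cref{thm:spec} can be taken to be $O_K(\log(2/\theta))$.

\subsection{Organization}
\Cref{sec:prelim} collects notation and quoted results. \Cref{sec:main} deduces \Cref{thm:main} from \Cref{thm:torus}. \Cref{sec:torus} proves \Cref{thm:torus} from \Cref{thm:spec} and one key lemma, \Cref{lem:structure}. \Cref{sec:spec} proves \Cref{thm:spec}, and \Cref{sec:pairing,sec:structure} prove the key lemma.

\section{Preliminaries}\label{sec:prelim}

From now on logarithms are to base $2$. We write $\HH$, $\II$ and $\KL$ for entropy, mutual information and relative entropy, and $tX$ for the $t$-fold sumset of $X$. Put $\chi_\gamma(x)=e^{2\pi i\gamma\cdot x}$. A \emph{subgroup} of $\Z^D$ will always mean one with torsion-free quotient, and the \emph{span} of a set is the least such subgroup containing it. Thus $U^\perp$ is a subtorus of codimension $\rk U$.

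If $\mu$ is $K$-spread, Parseval's identity gives
\begin{equation}\label{eq:parseval}
|\Spec_\theta(\mu)\cap U|\le\theta^{-2}2^{K\rk U}.
\end{equation}
For finite $X\subset\Spec_\theta(\mu)$, the Cauchy--Schwarz inequality gives $\E_{\gamma,\gamma'\in X}|\hat\mu(\gamma-\gamma')|\ge\theta^2$. Hence
\begin{equation}\label{eq:pos}
\Pr_{\gamma,\gamma'\in X}\big[\gamma-\gamma'\in\Spec_{\theta^2/2}(\mu)\big]\ge\theta^2/2.
\end{equation}

Given a subgroup $U$, let $s\sim\mu$, let $z=s+U^\perp$, and define
\[
m_\gamma(z)=\E[\chi_\gamma(s)\mid z],\qquad b_U(\gamma)=\E|m_\gamma|^2,\qquad \kappa_U(\gamma,\xi)=\E|m_{\gamma+\xi}-m_\gamma m_\xi|^2.
\]
The quantities $|m_\gamma|$, $b_U$ and $\kappa_U$ depend only on cosets of $U$. The first increases in mean square with $U$, and by Bessel's inequality,
\begin{equation}\label{eq:pin}
\text{adding $\xi$ to $U$ increases $b_U(\gamma)$ by at least $\kappa_U(\gamma,\xi)$.}
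\end{equation}
So if $\gamma$ and $\xi$ are independent random characters, we can make $\E\kappa_U(\gamma,\xi)\le\eps$ by increasing $\rk U$ by at most $1/\eps$. The next proposition says that conditioning determines few characters.

\begin{proposition}\label{prop:rigid}
For each $K$ there is $\eps_0>0$ with the following property. Let $\mu$ be $K$-spread, $U$ a subgroup, and $p>0$. For all $z$ outside a set of probability $p$, if $\gamma_1,\dots,\gamma_j$ are linearly independent modulo $U$ and $\sum_i(1-|m_{\gamma_i}(z)|^2)\le\eps_0j$, then $j\le K\rk U+\log(2/p)$.
\end{proposition}

\begin{proof}
Discard the $z$ at which the image of $\mu$ has density below $p$. For almost every other $z$, the conditional law of $(\chi_{\gamma_i}(s))_i$ has density at most $2^{K(j+\rk U)}/p$. With conditional probability at least $1/2$, half of the $\chi_{\gamma_i}(s)$ lie within $2\sqrt{\eps_0}$ of $m_{\gamma_i}(z)$. For small $\eps_0$, this event has Haar measure at most $2^{-(K+1)j}$.
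\end{proof}

We use four results from the literature.

\begin{enumerate}[(A)]
\item \emph{Moderate doubling} \cite{CZ}. For each $\eps>0$ there is $L$ such that, for independent random variables $X,Y$ in $\F_2^D$, some quotient map $\pi$ with kernel of dimension at most $L(\HH(X)+\HH(Y))$ satisfies
\[
\HH(\pi X+\pi Y)\ge\HH(\pi X)+\HH(\pi Y)-\eps(\HH(X)+\HH(Y)).
\]
\item \emph{Weak polynomial Freiman--Ruzsa over $\Z$} \cite{GGMT}, combined with the Balog--Szemer\'edi--Gowers theorem. Let $X\subset\Z^D$ be finite and $Q\ge2$. If at least $|X|^2/Q$ pairs from $X$ have their difference in a given set of size at most $Q|X|$, then some $Q^{-O(1)}|X|$ elements of $X$ have span of rank $O(\log Q)$.
\item \emph{Reverse hypercontractivity} \cite{Bor}. Let $Z,Z'$ be jointly Gaussian standard vectors whose cross-covariance has operator norm at most $\lambda<1$. For $[0,1]$-valued $u,v$ we have $\E u(Z)v(Z')\ge(\E u\cdot\E v)^{1/(1-\lambda)}$.
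\item \emph{Complex hypercontractivity} \cite{Wei}. Let $T_\zeta$ multiply the degree $k$ Hermite component by $\zeta^k$. Then $T_\zeta$ is a contraction on Gaussian $L^4$ for all $\zeta$ in the lens $\{|\zeta\pm i/\sqrt3|<2/\sqrt3\}$, which contains $[0,1)$.
\end{enumerate}

\section{Proof of \texorpdfstring{\Cref{thm:main}}{Theorem 1}}\label{sec:main}

We begin with the deduction of the main theorem from \Cref{thm:torus}.

\main*

We use a substitute for Bohr sets. An \emph{$(r,b)$-gauge} on $\Z_N$ is a symmetric subadditive function $|\cdot|$ with $|0|=0$ such that $\#\{t:|t|\le\delta\}\ge\delta^re^{-b}N$ for all $0<\delta\le1$. Its \emph{measure} is the probability measure proportional to $e^{-|t|}$.

\begin{lemma}\label{lem:increment}
Let $\alpha,\eps\in(0,1)$, let $\ell$ be sufficiently large, and let $N\le e^{\ell^2}$ be prime. Let $\beta$ be the measure of an $(r,b)$-gauge with $r\le\ell$ and $e^{2r\ell+b}<N$, and suppose $\beta(A)\ge\alpha$. Then either $A-A$ contains a progression with $M=\lceil e^\ell\rceil$ terms and nonzero difference, or a translate of $A$ has measure at least $\beta(A)+\alpha^3/10^7$ for some $(r+\eps\ell,\,b+O_{\alpha,\eps}(\ell\log\ell))$-gauge.
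\end{lemma}

\begin{proof}[Proof of \Cref{thm:main}]
Assume $C\ge1$. Choose a prime $N'\in(4N,8N]$ and put $\ell=C\sqrt{\log N'}$. For some $t$, the set $A'=A\cap(t-B)$ has density at least $\alpha^2/64$ in $\Z_{N'}$, and $A'-A'+t\subset A+B$. Apply \Cref{lem:increment} repeatedly to $A'$, starting from the zero gauge. There are $O_\alpha(1)$ increments. If $\eps$ is small in terms of $\alpha$ and $C$, the hypotheses hold throughout, so the process ends with a progression. A progression modulo $N'$ contained in $[2N]$ is a progression of integers.
\end{proof}

\begin{proof}[Proof of \Cref{lem:increment}]
Assume that the first alternative fails. Fix $\eta>0$ such that $40\eta$ is less than the constant given by \Cref{thm:torus} for $(\alpha/2,\eps/2)$. Let $\beta_0\propto e^{-\ell^9|t|}$, and let $\nu$ be its $\lceil\ell^4\rceil$-fold convolution power. Translation by $u$ changes $\beta_0$ and $\nu$ pointwise by a factor at most $e^{\ell^9|u|}$. There is $q\ne0$ with $|q|\le e^{-2\ell}$, and every $M$-term progression with difference $q$ leaves $A-A$. So independent $t,t'\sim\nu$ satisfy
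\[
\Pr[t'-t\notin A-A]\ge1/(2M).
\]

\emph{A torus model.} The function $\Phi(s)=\sum_y\sqrt{\beta(y)\beta(y+s)}\,1_A(y)1_A(y+s)$ vanishes off $A-A$. Its Fourier coefficients are nonnegative with sum $\beta(A)$. Sample $d=O(\ell/\eta^2)$ frequencies in proportion to these coefficients. By Hoeffding's inequality we obtain a homomorphism $\psi\colon\Z_N\to\T^d$ such that, with $\Phi_1(x)=\frac{\beta(A)}d\sum_i\cos2\pi x_i$,
\[
\Pr\big[|\Phi(t'-t)-\Phi_1(\psi(t'-t))|>\eta/2\big]\le M^{-4}.
\]
Let $R=\lceil\ell^2\rceil$, and let $k$ be the probability density on $\T^d$ proportional to $\prod_i(1+\cos^2\pi x_i)^R$. Obtain $x,x'$ from $\psi(t),\psi(t')$ by adding independent samples from $k$. The event $\mathcal B$ that $|\Phi(t'-t)-\Phi_1(x'-x)|>\eta$ has probability at most $M^{-3}$. In particular $\Pr[\Phi_1(x'-x)\le\eta]\ge1/(3M)$.

Let $\Lambda$ be the span of those $a\in[-R,R]^d\cap\Z^d$ with $|\E_{u\sim\beta_0}\chi_a(\psi(u))|\ge1/2$, and let $H=\Lambda^\perp$. The density of $x$ is at least $2^{-Rd}$. Its Fourier coefficients outside $\Lambda$ have total size at most $(2R+1)^d2^{-\ell^4}$. It is therefore constant up to a factor $1+o(1)$ on each coset of $H$.

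Put $f_y(x)=\E[1_A(y+t)\mid x]$. We have $\Pr[|t|>2/\ell]\le e^{-\ell^4/2}$, while $\max k/\min k=e^{O(\ell^3)}$. So given any $x$, we have $|t|\le2/\ell$ with probability $1-o(1)$. Uniformly in $x,x'$, it follows that
\[
\E_{y\sim\beta}f_y(x)=\beta(A)+o(1),\qquad \E_{y\sim\beta}f_y(x)f_y(x')\le\Phi_1(x'-x)+\eta+2\Pr[\mathcal B\mid x,x']+o(1).
\]
By averaging and Markov's inequality, there are $x_0,x_0'$ and a set $S\subset H$ of measure at least $1/(8M)$ such that
\[
\E_{y\sim\beta}\E_{h\in H}f_y(x_0+h)f_y(x_0'+h+s)\le5\eta\qquad(s\in S).
\]

\emph{An increment on the torus.} Let $v=\alpha^3/10^6$. We claim that some $f_y$ has average greater than $\beta(A)+v$ on a coset of a subtorus $U^\perp\subset H$, of codimension $c\le\eps\ell$ in $H$. Otherwise, Markov's inequality gives $y$ such that both $f_y(x_0+\cdot)$ and $f_y(x_0'+\cdot)$ have mean at least $\beta(A)-5v$ on $H$, and their correlation is at most $40\eta$ on half of $S$. This contradicts \Cref{thm:torus} with parameters $(\alpha/2,\eps/2,2\ell)$.

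\emph{Returning to $\Z_N$.} Let $\omega$ be the law of $t$ given that $x$ lies in this coset. Then $\omega(A-y)\ge\beta(A)+v-o(1)$. Using the sup metric on $\T^d$, define
\[
|u|'=\ell^{14}\big(|u|+\dist(\psi(u),U^\perp)\big).
\]
The function $\log k$ is $\pi Rd$-Lipschitz. So translation by $u$ with $|u|'\le\ell^3$ changes $\omega$ by a factor $1+o(1)$. Such $u$ carry all but $o(1)$ of the measure $\beta'\propto e^{-|u|'}$. Hence some translate of $A$ has $\beta'$-measure at least $\beta(A)+v/2$.

It remains to count the points of small gauge. Choose linearly independent $a_1,\dots,a_j$ spanning $\Lambda$ from the vectors that define it. The near-invariance of $\beta_0$ gives $\|a_i\cdot\psi(u)\|_{\T}\le\ell^9|u|$. Let $0<\delta\le1$, and let $O$ be the $\delta/2$-neighborhood of $U^\perp$. The quotient $\T^d/U^\perp$ is the image of a ball of radius $1/2$ in a normed space of dimension $j+c$, so $O$ has measure at least $(\delta/3)^{j+c}$. For $|u|\le\delta$, the sets $\psi(u)+O$ all lie in $\{x:\|a_i\cdot x\|_\T\le\ell^{10}\delta\text{ for all }i\}$, which has measure at most $(2\ell^{10}\delta)^j$. Thus some point lies in a $\delta^c\ell^{-O(d)}$ fraction of these sets. Taking differences,
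\[
\#\{u:|u|'\le3\ell^{14}\delta\}\ge\delta^{r+c}\ell^{-O(d)}e^{-b}N.\qedhere
\]
\end{proof}

\section{Proof of \texorpdfstring{\Cref{thm:torus}}{Theorem 2}}\label{sec:torus}

\torus*

\paragraph{Warmup to \Cref{thm:torus}.} Suppose the set of bad shifts carries a product measure $\mu$ whose coordinates have bounded densities. Suppose also that $f$ and $g$ are functions of $X=\sqrt{2/D}\sum_i\cos2\pi x_i$, as in Ruzsa's example. For uniform $x$ and $s\sim\mu$, the pair $(X(x),X(x+s))$ is nearly Gaussian, with correlation bounded away from $\pm1$. By (C), $\E f(x)g(x+s)$ is bounded below, which is a contradiction. In general we can only make $\mu$ spread. The work lies in finding characters that play the role of the coordinates.

\paragraph{Setup.} Suppose the theorem fails for $(\alpha,\eps)$, and take counterexamples with $\eta\to0$ and $\ell\to\infty$. Let $S$ be the set of bad shifts and $K=\lceil4/\eps\rceil+2$. Choose a coset $W$ of a subtorus $H$ for which
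\[
\log(\text{density of $S$ on $W$})-(K-1)\operatorname{codim}W
\]
is within $1$ of its supremum. Then $\operatorname{codim}W\le\eps\ell/2$. The uniform measure $\mu$ on $S\cap W$, translated to $H$, is $K$-spread and has density at most $2^{K\ell}$.

By Markov's inequality, there is $x_0$ with three properties: $g$ has mean at least $\alpha/2$ on $x_0+W$; $f$ has mean at least $\E f+\alpha^3/10^4-8\alpha^2/10^4$ on $x_0+H$; and the average of $f(x)g(x+s)$ over $x\in x_0+H$ and $s\in S\cap W$ is at most $8\eta/\alpha$. We restrict to these cosets and rename $H$ as $\T^D$.

Now pass to an ultraproduct, and write $n$ for the infinite number $\ell$. All objects are internal. \emph{Fixed} and $O(1)$ mean standard, and $o(1)$ means infinitesimal. A number is \emph{small} if it is at most $n^{o(1)}$, and a subgroup is small if its rank is. We have
\begin{equation}\label{eq:zero}
\E g\ge\alpha/2,\qquad\E fh=o(1),\qquad\text{where }h(x)=\E_{s\sim\mu}g(x+s).
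\end{equation}
For small $U$, the hypothesis on $f$ shows that it has mean at least $\alpha/2$ on all but an $\alpha/500$ fraction of the cosets of $U^\perp$. By Chang's lemma \cite{Cha}, the span of $\Spec_\theta(\mu)$ has rank $O(n)$ for fixed $\theta$. \Cref{thm:spec}, applied to quotient tori, therefore gives
\begin{equation}\label{eq:poly}
|\Spec_\theta(\mu)|\le n^{O(1)},\qquad|\Spec_\theta(\mu)\cap(\gamma+U)|\le(\rk U+2)^{O(1)}.
\end{equation}

The key lemma says that $h$ is close to a polynomial in characters that satisfy almost no relations.

\begin{restatable}{lemma}{structure}\label{lem:structure}
For each fixed $\eps>0$ there are a small subgroup $U$, small infinite numbers $L$ and $t$ with $t>L^k$ for every fixed $k$, a symmetric weight $w\ge0$ of hyperfinite support on $\Z^D/U$, and a real function $F$ with $\|h-F\|_2\le\eps$, such that the following hold.
\begin{enumerate}[(a)]
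\item $\sum_jw(j)^2\le L^{O(1)}$, and $\sum_{j\in U'/U}w(j)\le1/t$ for every small $U'\supseteq U$.
\item For fixed $k$, the sum of $w(j_1)\cdots w(j_k)$ over the zero-sum tuples that cannot be split into pairs $(j,-j)$ is at most $L^{O(1)}/t$.
\item $\sum_jw(j)^2\kappa_U(j,\xi)\le1/t$ for every $\xi$.
\item For every $x$, the function $v\mapsto F(x+v)$ on $U^\perp$ has the form
\begin{equation}\label{eq:adm}
\sum_{k\le O(1)}\ \sum_{j_1,\dots,j_k\ne0}a(j_1,\dots,j_k)\,\chi_{j_1}\cdots\chi_{j_k},\qquad|a(j_1,\dots,j_k)|\le L^{O(1)}\prod_iw(j_i),
\end{equation}
where only tuples with $j_i\ne\pm j_{i'}$ for $i\ne i'$ occur.
\end{enumerate}
\end{restatable}

Call a formal polynomial $P$ as in \eqref{eq:adm} \emph{admissible}, and call it \emph{reduced} if it also satisfies the last condition in (d). Write $P(\chi)$ for the resulting function on $U^\perp$. Write $P(Z)$ for the result of replacing each $\chi_j$ by a standard complex Gaussian $Z_j$, where $Z_{-j}=\overline{Z_j}$ and these variables are otherwise independent.

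Admissible polynomials are closed under products and conjugation. Paired tuples in which some $\pm j$ occurs four or more times are negligible by (a). Together with (b), this gives
\begin{equation}\label{eq:moments}
\E P(\chi)=\E P(Z)+o(1).
\end{equation}
The law of a Gaussian polynomial need not be determined by its moments, so one more step is needed.

\begin{lemma}\label{lem:transfer}
Let $P$ be real and admissible with $\|P(Z)\|_2=O(1)$. Fix a real $\Phi\in C_0(\mathbb R)$ and $\eps>0$. Then some real reduced admissible $R$ satisfies $\|R(Z)-\Phi(P(Z))\|_2\le\eps$ and $\|R(\chi)-\Phi(P(\chi))\|_2\le\eps$. The implied constants for $R$ depend only on $\Phi$, $\eps$ and those for $P$. In particular $\E\Phi(P(\chi))=\E\Phi(P(Z))+o(1)$.
\end{lemma}

\begin{proof}
The functions $(y-\zeta)^{-1}$ with $\zeta\notin\mathbb R$ span a dense subspace of $C_0(\mathbb R)$. So it suffices to treat these, allowing complex $R$, and then take real parts.

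Let $u=(P(Z)-\zeta)^{-1}$. It is a bounded Lipschitz function of a polynomial of bounded degree, so $\|T_\rho u-u\|_4\le\eps$ for some fixed $\rho<1$. Let $\varphi$ map the unit disc conformally onto the lens in (D), with $\varphi(0)=0$. Then $T_{\varphi(\cdot)}u$ is a bounded holomorphic $L^4$-valued function. Truncate its Taylor series and evaluate at $\varphi^{-1}(\rho)$. This approximates $u$ to within $2\eps$ in $L^4$ by a fixed linear combination of boundedly many of its Hermite components.

The Hermite coefficients of $u$ are given by $\E\,\partial_{j_1}\cdots\partial_{j_k}u$. By the chain rule, H\"older's inequality and (a), these have size at most $L^{O(1)}\prod_iw(j_i)$. By (a) again, the Hermite terms with some $j_i=\pm j_{i'}$ contribute $o(1)$ in $L^2$, and hence in $L^4$. Deleting them leaves a reduced admissible $R$ with $\|R(Z)-u\|_4\le3\eps$.

Now $\|(P(Z)-\zeta)R(Z)-1\|_2=O(\eps)$. By \eqref{eq:moments}, the same holds with $\chi$ in place of $Z$. Divide by $P(\chi)-\zeta$, which has modulus at least $|\operatorname{Im}\zeta|$, and rescale $\eps$.
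\end{proof}

\begin{proof}[Proof of \Cref{thm:torus}]
Put $\lambda=\sqrt{1-\eps_0}$, with $\eps_0$ from \Cref{prop:rigid}, and set
\[
q=\alpha/100,\qquad\eta_0=(q\alpha/4)^{1/(1-\lambda)},\qquad\tau=q\eta_0,\qquad\Phi(y)=\max(0,1-|y|/\tau).
\]
Let $f'=\Phi(h)$. Then $\E f'h\le\tau$, and $\E f(1-f')=o(1)$ by \eqref{eq:zero}. We will contradict the first inequality.

Fix $\eps_1$ much smaller than $\eta_0\alpha$, and apply \Cref{lem:structure} with $\eps=\eps_1\tau\sqrt\alpha/10$. Call a coset of $U^\perp$ \emph{good} if on it $f'$ has mean at least $\alpha/3$, $\|F\|_2\le20/\sqrt\alpha$, and $\|f'-\Phi(F)\|_2\le\eps_1$. All but an $\alpha/40$ fraction of the cosets are good.

For $z=s+U^\perp$, choose $s_z\in z$. Define
\[
\mathcal T_zu(y)=\E[u(y+s_z-s)\mid z],\qquad\phi_z(j)=\E[\chi_j(s_z-s)\mid z],
\]
so that $\mathcal T_z$ multiplies $\chi_j$ by $\phi_z(j)$. Let $\phi'_z(j)=\phi_z(j)$ if $|\phi_z(j)|\le\lambda$, and $\phi'_z(j)=0$ otherwise. By \Cref{prop:rigid}, with probability at least $0.9$ these differ only on a small subgroup. Telescoping with (c) and using (a), we find that for any fixed $k_0$, with probability at least $1/2$,
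\begin{equation}\label{eq:mult}
\sum_{j_1,\dots,j_k}\prod_iw(j_i)^2\,\Big|\phi_z\Big(\sum_ij_i\Big)-\prod_i\phi'_z(j_i)\Big|^2\le t^{-1/2}\qquad(k\le k_0).
\end{equation}

On a good coset, write $F=P(\chi)$, and let $R$ be given by \Cref{lem:transfer} for $\Phi$ and $\eps_1$. The degree of $R$ is at most a fixed $k_0$ independent of the coset. Fix $z$ satisfying \eqref{eq:mult}. Let $R_z$ be obtained by multiplying each coefficient of $R$ by $\prod_i\phi_z'(j_i)$. By \eqref{eq:moments} and \eqref{eq:mult}, $\|\mathcal T_zR(\chi)-R_z(\chi)\|_2=o(1)$. So on this coset
\begin{equation}\label{eq:close}
\|\mathcal T_zf'-R_z(\chi)\|_2\le3\eps_1.
\end{equation}

Let $\mathcal N$ be the Gaussian noise operator with correlations $\phi_z'(j)$. Since $R$ is reduced, $R_z(Z)=\mathcal NR(Z)$. This is within $\eps_1$ in $L^2$ of $\mathcal Nu$, where $u=\Phi(P(Z))$. We have $\E u\ge\alpha/4$, so (C) gives $\Pr[\mathcal Nu<\eta_0]\le q$. Hence $R_z(Z)\in[3\eta_0/4,2]$ with probability at least $1-2q$. Applying \Cref{lem:transfer} to $R_z$, and then \eqref{eq:close}, shows that $\mathcal T_zf'\ge\eta_0/4$ on all but a $4q$ fraction of the coset.

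Thus $\mathcal T_zf'\ge\eta_0/4$ outside a subset of $\T^D$ of measure $\alpha/10$. Since $\E g\ge\alpha/2$,
\[
\E f'h=\E_z\E_y\,g(y+s_z)\,\mathcal T_zf'(y)\ge\tfrac12\cdot\tfrac{2\alpha}5\cdot\tfrac{\eta_0}4>\tau.\qedhere
\]
\end{proof}

\section{Proof of \texorpdfstring{\Cref{thm:spec}}{Theorem 3}}\label{sec:spec}

\spectrum*

This section is finitary. Write $S_m=\Spec_{2^{-m}}(\mu)$ for $m\ge1$, and $\Gamma=\Spec_\theta(\mu)$. Implied constants may depend on $K$ and $\theta$. We first show that subsets of $S_m$ grow almost freely under addition. Since there is limited room to grow, $t\Gamma$ must be small when $t$ is a small multiple of $D$. This will force a constant fraction of $\Gamma$ into a subgroup of rank $D/2$.

\begin{lemma}\label{lem:growth}
For every positive integer $r$ and nonempty $X\subset S_m$, we have $\log|rX|\ge\frac r2\log|X|-O_r(m)$.
\end{lemma}

\begin{proof}
We start by improving \eqref{eq:parseval}. For each $\eta>0$ there is $K'$ with
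\begin{equation}\label{eq:subexp}
\log|S_m\cap U|\le\eta\rk U+K'm.
\end{equation}
Suppose this fails, and put $d=\rk U$. Then $m\le Kd/(K'-2)$ by \eqref{eq:parseval}. Given $\delta>0$, for large $K'$ the pigeonhole principle gives $m'=3^im\le\delta d$ with $|S_{3m'}\cap U|\le2^{\delta d}|S_{m'}\cap U|$. By \eqref{eq:pos} and (B), a $2^{-O(\delta d)}$ fraction of $S_{m'}\cap U$ has rank $O(\delta d)$. Now \eqref{eq:parseval} gives $\log|S_{m'}\cap U|=O(\delta d)$, a contradiction for small $\delta$.

For independent $X_1,\dots,X_r$, write $\Sigma=\sum_i\HH(X_i)$ and $\Delta=\Sigma-\HH(\sum_iX_i)$. Over $\F_2$, there is a quotient with kernel of dimension at most $L_r\Sigma$ in which $\Delta\le\Sigma/2$. Indeed, as long as $\Delta>\Sigma/2$, some pair $(X_1+\dots+X_{i-1},X_i)$ loses entropy at least $\Sigma/2r$ on addition. By (A), a quotient by $O_r(\Sigma)$ dimensions halves this lower bound on the loss, and so lowers the total entropy of the pair by at least $\Sigma/4r$. The potential $\sum_i(\HH(X_i)+\HH(X_1+\dots+X_i))$ is comparable to $\Sigma$ and decreases geometrically. The dimensions used therefore sum to $O_r(\Sigma)$.

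Now let the $X_i$ take values in $S_m$. We prove $\Delta\le\Sigma/2+O_r(m)$ by induction on the total size of the supports. Let $G$ be the lattice generated by the differences within the supports. If $\rk G\le L_r\Sigma$, then \eqref{eq:subexp} with $\eta=1/(2rL_r)$ gives $\Sigma=O_r(m)$. Otherwise, translate the $X_i$ into $G$ and apply the previous paragraph in $G/2G$. We get a nonzero homomorphism $\pi$ on $G$ such that the $\pi X_i$ satisfy $\Delta\le\Sigma/2$. Some $\pi X_i$ is nonconstant, so the induction hypothesis applies after conditioning on all the $\pi X_i$. The inequality
\[
\HH\Big(\sum X_i\Big)\ge\HH\Big(\sum\pi X_i\Big)+\HH\Big(\sum X_i\Bigm|\pi X_1,\dots,\pi X_r\Big)
\]
completes the induction. Finally, take each $X_i$ uniform on $X$.
\end{proof}

\begin{lemma}\label{lem:sumsets}
For all sufficiently small $\eta>0$ and all $1\le t\le D$, we have $\log|t\Gamma|=O_\eta(t^{1-\eta}D^\eta)$.
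\end{lemma}

\begin{proof}
Let $G(t)=\log|t\Gamma|$, and choose $t\le D$ maximizing $G(t)/t^{1-\eta}$. It suffices to show $G(t)=O_\eta(t)$. We first find $X\subset t\Gamma\cap S_{O(t)}$ with $G(t)=O(\log|X|)$. For bounded $t$, take $X=\Gamma$.

Otherwise let $k=\lfloor ct\rfloor$, with $c>0$ small in terms of $\theta$, and let $X=2k\Gamma\cap\Spec_{\theta^{2k}/2}(\mu)$. Given $\gamma_1,\dots,\gamma_t\in\Gamma$, choose $2k$ independent uniform indices and put
\[
\xi=\gamma_{i_1}+\dots+\gamma_{i_k}-\gamma_{i_{k+1}}-\dots-\gamma_{i_{2k}}.
\]
H\"older's inequality gives $\E|\hat\mu(\xi)|\ge\theta^{2k}$. The probability that at least $k/10$ draws repeat an earlier index is at most $4^k(2k/t)^{k/10}<\theta^{2k}/2$. So some $\xi\in X$ has at least $1.8k$ indices drawn exactly once. Subtracting it from $\sum_i\gamma_i$ shows that
\[
t\Gamma\subset X+\{2\gamma:\gamma\in k\Gamma\}+\lfloor t-1.6k\rfloor\Gamma.
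\]
With $u=k/t$, maximality gives $G(t)\le\log|X|+(u^{1-\eta}+(1-1.6u)^{1-\eta})G(t)$. For small $\eta$ the coefficient is at most $1-c/4$, as required.

If $rt\le D$, then \Cref{lem:growth} and maximality give $\log|X|\le2r^{-\eta}G(t)+O_r(t)$. If $rt>D$, then \eqref{eq:parseval} gives $\log|X|=O_r(t)$. Take $r$ large.
\end{proof}

\begin{lemma}\label{lem:capture}
There is an absolute constant $C_0$ with the following property. Let $\sigma$ be a finitely supported symmetric probability measure on $\Z^D$, and put $a(T)=-\log\sigma^{*T}(0)$. Suppose $a(T)\le L+hT$ for all even $T$, where $L\ge h\ge1$. Then some subgroup of rank at most $C_0Lh^{C_0}$ has $\sigma$-measure at least a positive constant depending only on $h$.
\end{lemma}

\begin{proof}
Suppose first that $h\le4$. Take an even $T\in[L,L+2]$ and draw $64T$ samples from $\sigma$. The expected number of zero-sum subfamilies is at least $\binom{64T}T2^{-5T}\ge2^T$. This number is at most $2^j$, where $j$ counts the samples lying in the span of earlier ones. So some subgroup of rank at most $64T$ has measure at least $2^{1/64}-1$.

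For $h>4$ we construct a symmetric $\sigma'$, with $\KL(\sigma'\|\sigma)\le40h$, that satisfies the hypothesis with parameters $(O(L),h/2)$ and an absolute implied constant. The lemma then follows by iteration, because $\sigma'(U)\ge q$ implies $\sigma(U)\ge2^{-(40h+1)/q}$.

The function $a$ is concave on the even integers, as $\sigma^{*T}(0)=\int\hat\sigma^T$. Put $r=160$. By pigeonholing $a(T)/T$, we find a power of two $T$ with $2^rL/h\le T=O(L/h)$ and $2a(T)-a(2T)\le4Th/2^r$. Let $\gamma_1,\dots,\gamma_T$ be samples from $\sigma$ conditioned to sum to zero, with partial sums $Y_k$. Define
\[
J(k)=\E\,\KL\big(\mathrm{law}(\gamma_k\mid Y_k)\,\|\,\sigma\big)=\E\log\frac{\sigma^{*(k-1)}(Y_{k-1})}{\sigma^{*k}(Y_k)}.
\]
By exchangeability and the Markov property, $J(k)-J(k')=\II(\gamma_k;Y_k\mid Y_{k'})\ge0$ for $k\le k'$. Also $\HH(Y_k)\le\sum_{i\le k}J(i)\le\sum_{i\le T}J(i)=a(T)$. Since $Y_k$ and $Y_{T-k}$ have the same law, Jensen's inequality gives
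\[
\sum_{k<i\le T-k}J(i)=-\E\log\frac{\sigma^{*(T-k)}(Y_k)}{\sigma^{*k}(Y_k)}\ge a(2T-2k)-a(T).
\]
For $k=T/2^r$ this yields $kJ(k)\le2a(T)-a(2T-2k)\le8kh$. Hence some $k\in[T/2^r,T/2]$ has $J(k)\le8h$ and $J(k)-J(2k)\le8h/r$.

Given $Y_{2k-1}$, the mutual information of $\gamma_k$ with $Y_{k-1}$ equals that with $Y_k$, by symmetry. By Markov's inequality we can fix the value of $Y_{2k-1}$ so that three things hold. The law $\sigma_0$ of $\gamma_k$ has $\KL(\sigma_0\|\sigma)\le40h$. Both mutual informations are at most $h/4$. Finally, $\HH(Y_{k-1})$ and $\HH(Y_k)$ are at most $5a(T)=O(L)$.

View $(Y_{k-1},Y_k)$ as a random edge of a weighted bipartite graph, and run the associated stationary walk for $t$ steps. Let $\sigma'$ be the symmetrization of $\sigma_0$. The sequence of steps has relative entropy at most $t(h/4+1)\le th/2$ with respect to $\sigma'^{\otimes t}$. The law $Q$ of their sum has entropy $O(L)$, since the sum is the difference of the endpoints. By Jensen's inequality,
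\[
-\log\sigma'^{*2t}(0)\le2\KL(Q\|\sigma'^{*t})+\HH(Q)\le2t\cdot h/2+O(L).\qedhere
\]
\end{proof}

\begin{proof}[Proof of \Cref{thm:spec}]
Let $\sigma$ be uniform on $\Gamma$, and fix $\eta<1/(2C_0+2)$ as in \Cref{lem:sumsets}. For $0<\delta<1$, that lemma gives
\[
a(2t)\le\log|t\Gamma|=O(\delta^{1-\eta}D+\delta^{-\eta}t).
\]
This also holds for $t>D$, by subadditivity. For a small constant $\delta$ and large $D$, \Cref{lem:capture} gives a subgroup $U$ of rank at most $D/2$ containing $\Omega(|\Gamma|)$ elements of $\Gamma$. The image of $\mu$ in $\T^D/U^\perp$ is again $K$-spread. After $O(\log D)$ iterations the rank is bounded, and \eqref{eq:parseval} finishes the proof.
\end{proof}

\section{Relations in the Large Spectrum}\label{sec:pairing}

We return to the setup of \Cref{sec:torus}. In this section we show that an equation among large Fourier coefficients has about as many solutions as a pairing only when it comes from one.

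We count using Hrushovski's coarse dimension; see \cite{Hru} and \cite[Section 2.1]{BB}. Let $C$ be a countable set of internal parameters, including $n$ and $\mu$. Definability refers to the language of set theory. If $a$ lies in a $C$-definable set of size $n^{O(1)}$, let $\delta(a/C)$ be the infimum of the standard part of $\log|X|/\log n$ over $C$-definable $X\ni a$. We use the following standard facts.
\begin{enumerate}[(i)]
\item $\delta(ab/C)=\delta(a/Cb)+\delta(b/C)$, and $\delta(a/C)$ cannot increase when $C$ is enlarged.
\item Given a decreasing sequence of $C$-definable sets, each of size between $n^{c-o(1)}$ and $n^{O(1)}$, some common element $a$ has $\delta(a/C)\ge c$. In particular, for $C'\supseteq C$, any $a$ has a \emph{copy} $a'$, of the same type over $C$, with $\delta(a'/C')=\delta(a/C)$.
\item If $a,a'$ have the same type over $C$, then for any $W'$ there is $W$ such that $(a,W)$ and $(a',W')$ have the same type over $C$.
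\end{enumerate}
We say $a$ is \emph{algebraic} over $C$ if $\delta(a/C)=0$. Elements are \emph{independent} if their dimensions add. An extension $C'\supseteq C$ is \emph{free for $a$} if $\delta(a/C')=\delta(a/C)$.

Fix a small subgroup $U_0$, included in all parameter sets, and work in $\Z^D/U_0$. All subgroups below contain $U_0$. An element is \emph{$\theta$-biased} if it is the image of an element of $\Spec_\theta(\mu)$, and \emph{biased} if this holds for some fixed $\theta>0$. A biased element $p$ of positive dimension is \emph{prime} over $C$ if there is no extension, free for $p$, over which $p=u+v$ with $u,v$ independent, of positive dimension, and algebraic over $p$.

\begin{restatable}{lemma}{pairing}\label{lem:pairing}
Let $p_1,\dots,p_k$ be biased, with $C$-definable sum. Then $\delta(p_1\dots p_k/C)\le\frac12\sum_i\delta(p_i/C)$. If equality holds and all $p_i$ are prime, then they can be split into pairs whose sums are algebraic over $C$.
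\end{restatable}

We first record a consequence of \Cref{prop:rigid}. Let $\mathcal E$ be an event determined by $z=s+U^\perp$, of probability at least a fixed $p>0$. Then
\begin{equation}\label{eq:few}
\#\big\{\theta\text{-biased }x:\ \E[1_{\mathcal E}(1-|m_x|^2)]\le\eps_0p/4\big\}\le(\rk U+2)^{O(1)}.
\end{equation}
Indeed, take a maximal family of such $x$ that is linearly independent modulo $U$. By Markov's inequality, \Cref{prop:rigid} applies to it at some $z\in\mathcal E$. So it has size $O(\rk U+1)$, and \eqref{eq:poly} gives \eqref{eq:few}.

Call $W$ a \emph{message between $x$ and $y$} over $C$ if $\delta(x/CWy)=\delta(x/Cy)$ and $\delta(y/CWx)=\delta(y/Cx)$. Informally, it reveals only information that $x$ and $y$ share.

\begin{lemma}\label{lem:message}
Given $x,y$, a small $C$-definable $U$, and a fixed $\eps>0$, there are a message $W$ between $x$ and $y$ and a small $CW$-definable $U'\supseteq U$ with $\kappa_{U'}(x,y)\le\eps$.
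\end{lemma}

\begin{proof}
Put $c=\frac12(\delta(x/Cy)+\delta(y/Cx))$ and fix a small $\eta>0$. Let $E\ni(x,y)$ be $C$-definable, with projections $X,Y$. After shrinking $E$, we may assume $|E|\ge n^{c-\eta}\sqrt{|X||Y|}$. Let $1/p=1/2+\eta$. Choose $u,v\ge0$ with $\sum u^p=\sum v^p=1$ to maximize $\Lambda=\sum_{(a,b)\in E}u(a)v(b)$. Then $\Lambda\ge\max(1,n^{c-O(\eta)})$.

By optimality, the distribution $P(a,b)=u(a)v(b)/\Lambda$ on $E$ has marginals $\pi=u^p$ and $v^p$. Moreover its conditional expectation operators $M,M^*$ are contractions from $L^p$ to $L^{p'}$. Interpolating with $L^1$ and iterating, for each fixed $\zeta>0$ we find a fixed $k$ such that $(MM^*)^k$ is a contraction from $L^{1/(1-\zeta)}$ to $L^2$. Testing on point masses bounds its Hilbert--Schmidt norm by $(\sum_a\pi(a)^{1-2\zeta})^{1/2}\le|X|^\zeta$. Choose $\zeta$ so that this is at most $n^{\eta/4}$.

By \eqref{eq:pin}, there is $U'\supseteq U$ of rank at most $2n^\eta$ with $\E_{a,a'\sim\pi}\kappa_{U'}(a,-a')\le n^{-\eta}$. As an average of squared covariances, $\kappa_{U'}(a,-a')$ equals $\langle e_a,e_{a'}\rangle$ for Hilbert space vectors $e_a$ of norm at most $1$. Therefore
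\[
(\E_P\kappa_{U'})^{2k}\le\|M^*e\|_2^{2k}\le\langle e,(MM^*)^ke\rangle\le n^{\eta/4}n^{-\eta/2}=o(1).
\]
A dyadic decomposition of $u$ and $v$ now gives $E'\subset E\cap(X'\times Y')$ on which $\kappa_{U'}\le\eps$, with $|E'|\ge n^{c-O(\eta)}\sqrt{|X'||Y'|}$.

By saturation, a single $W=(E',X',Y',U')$ works for all $E$ and $\eta$. By (ii) and (iii) we may assume that $(x,y)$ has maximal dimension in $E'$ over $CW$. Then $\frac12(\delta(x/CWy)+\delta(y/CWx))\ge c$, so $W$ is a message.
\end{proof}

\begin{lemma}\label{lem:triple}
Let $x_1+x_2+x_3=0$ with $x_1$ biased, and write $\omega=(x_1,x_2,x_3)$. Then $\delta(\omega/C)\le\frac12\sum_i\delta(x_i/C)$. If equality holds, then over some extension that is free for $\omega$,
\[
x_1=u_2-u_3,\qquad x_2=u_3-u_1,\qquad x_3=u_1-u_2,
\]
where $u_1,u_2,u_3$ are independent and algebraic over $\omega$. Moreover, any two of the $u_i$ are algebraic over their difference.
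\end{lemma}

\begin{proof}
\emph{The inequality.} Let $x_1$ be $\theta$-biased, and fix a sufficiently small $\eps>0$. Start with $U=U_0$. While some pair has $\kappa_U(x_i,x_j)>\eps$, apply \Cref{lem:message} with $\eps/4$, add the message to the parameters, and replace $U$ by $U'$. The law of total covariance gives
\[
\kappa_U(x_i,x_j)^{1/2}\le\kappa_{U'}(x_i,x_j)^{1/2}+(b_{U'}(x_i)-b_U(x_i))^{1/2}.
\]
So $b_U(x_i)$ rises by at least $\eps/4$, and the process stops after boundedly many steps.

At that point put $a_i=|m_{x_i}|$. Each $a_i$ differs from the product of the other two by at most a function $e$ with $\E e^2\le3\eps$. Hence $a_2\ge a_1-e$ and $a_2(1-a_1^2)\le2e$. The event $\{a_2\ge\theta/2\}$ thus has probability at least $\theta^2/4$, and \eqref{eq:few} shows that $x_1$ is algebraic over $x_2$ and the current parameters. The same holds for $x_3$. So $x_2$ and $x_3$ are algebraic over each other, and we may send $x_2$ as a last message between them. Now every dimension is zero.

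A message between two of the $x_i$ lowers the dimensions of both, and of $\omega$, by the same amount. It therefore raises $\delta(\omega)-\frac12\sum\delta(x_i)$ by half the drop in the third element. Since this quantity ends at zero, the inequality follows. In the case of equality, equality holds at every stage, and each message is free for the third element.

\emph{The case of equality.} The last assertion of the lemma follows from the others by counting dimensions. The decomposition is trivial after the last message, and we work backwards. Suppose it holds over $C''$, a free extension of $CW$, where $W$ is a message. Let $x$ be the third element, so $C''$ is free for $x$. Name the $u_i$ as $a,b,c$ so that, after changing the sign of $x$ if necessary, $x=a-b$ and $a\in\{u_2,u_3\}$.

Let $b_0$ be a copy of $b$ over $C''a$ that is independent of $a,b,c$. Next let $a_0$ be an independent copy of $a$ over $C''bb_0c$ such that $\xi=a-a_0$ is biased. This is possible by \eqref{eq:pos}, (ii) and (iii), because $a-b$ or $a-c$ is $\pm x_1$. Put $x_0=a_0-b_0$.

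The elements $x$, $x_0$, $x-\xi=a_0-b$ and $x_0+\xi=a-b_0$ all have the same type over $C''$. The inequality already proved therefore gives
\[
\delta(\xi/Cx)\le\tfrac12\delta(\xi/C),\qquad\delta(\xi/Cx_0)\le\tfrac12\delta(\xi/C).
\]
As $x$ and $x_0$ are independent over $C$, these two drops add, so $\xi$ is algebraic over $Cxx_0$.

Set $C'=Cx_0$. It is free for $\omega$, since $\delta(x_0/C''abc)=\delta(x_0/C)$. The elements $a'=a-a_0$, $b'=b-a_0$, $c'=c-a_0$ have the required differences. The first two are algebraic over $C'x$, and the third over $C'\omega$. Because $C''x_0$ is free for $x$, the dimensions of $a'$, $b'$ and $a'b'$ over $C'$ equal those over $C''x_0$, where $a_0$ is algebraic. So $a'$ and $b'$ are independent over $C'$. Finally, $\delta(x/C'c')\ge\delta(x/C''ca_0b_0)=\delta(x/C')$, so $c'$ is independent of them.
\end{proof}

\begin{lemma}\label{lem:quad}
Suppose $x+y+\xi+\xi'=0$, where $x,y$ are biased and $x$ is independent of each of $y$, $\xi$ and $\xi'$ separately. Then $x$ is algebraic.
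\end{lemma}

\begin{proof}
Fix $\eta>0$ and put $\Lambda=n^\eta$. Choose a definable set $Q\subset X\times Y\times\Xi\times\Xi'$ of zero-sum quadruples containing ours, where $X$ and $Y$ consist of $\theta$-biased elements. By independence, we can arrange that the uniform distribution $P$ on $Q$ satisfies $P(x,y)\le\Lambda/(|X||Y|)$ everywhere, and likewise for the pairs $(x,\xi)$ and $(x,\xi')$.

Sample a list $X_0$ of $\lceil\Lambda^3\rceil$ uniform elements of $X$, and let $P_0$ be the average over $x\in X_0$ of the measures $|X|P(x,\cdot)$. For each $x$, the matrix $|X|\sqrt{|\Xi||\Xi'|}\,P(x,\xi,\xi')$ has operator norm at most $\Lambda$, by Schur's test. By the matrix Hoeffding inequality \cite{Tro} and its scalar version, we can choose $X_0$ so that $P$ and $P_0$ agree to within $o(1)$ on two classes of functions: inner products $\langle e_\xi,e'_{\xi'}\rangle$ of unit vectors, and functions of $y$ bounded by $1$.

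By \eqref{eq:pin}, choose $U\supseteq X_0$ of rank at most $\Lambda^4$ with $\E_{X\times Y}\kappa_U\le\Lambda^{-2}$. Then $\E_P\kappa_U(x,y)=o(1)$. If $s,s'$ are conditionally independent given $z$, then $b_U(x+y)=\E\chi_\xi(s-s')\chi_{\xi'}(s-s')$, which is in the first class. On the support of $P_0$ we have $b_U(x+y)=b_U(y)$. Hence, up to $o(1)$,
\[
\E_P\E_z|m_xm_y|^2=\E_Pb_U(x+y)=\int b_U(y)\,dP_0=\E_P\E_z|m_y|^2.
\]
So for some $y\in Y$, at least $|X|/2\Lambda$ elements $x\in X$ satisfy $\E_z|m_y|^2(1-|m_x|^2)=o(1)$. Apply \eqref{eq:few} with $\mathcal E=\{|m_y|\ge\theta/2\}$. This gives $|X|\le n^{O(\eta)}$, and $\eta$ was arbitrary.
\end{proof}

\begin{proof}[Proof of \Cref{lem:pairing}]
Write $p_I=(p_i)_{i\in I}$ and $\Sigma_I=\sum_{i\in I}p_i$. By \Cref{lem:triple} and induction on $|I|$,
\[
2\delta(p_I/C)\le\sum_{i\in I}\delta(p_i/C)+\delta(\Sigma_I/C).
\]
This proves the inequality. Suppose equality holds and the $p_i$ are prime. For any partition $\{2,\dots,k\}=I\sqcup I'$, the displayed bounds for $I$ and $I'$ force equality in \Cref{lem:triple} for $(p_1,\Sigma_I,\Sigma_{I'})$, after translating the last entry by a constant. Since $p_1$ is prime, $u_2$ or $u_3$ has dimension zero. So $p_1$ is algebraic over one of $\Sigma_I,\Sigma_{I'}$ and independent of the other.

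Take $I$ minimal such that $p_1$ is algebraic over $\Sigma_I$, and let $j\in I$. If $|I|>1$, then $p_1$ is independent of each of $p_j$, $\Sigma_{I\setminus\{j\}}$ and $\Sigma_{I'}$, contradicting \Cref{lem:quad}. So $I=\{j\}$. As $p_j$ is also prime, the decomposition shows that $p_1+p_j$ is algebraic. Add this sum to $C$, remove the pair, and repeat.
\end{proof}

\section{Proof of \texorpdfstring{\Cref{lem:structure}}{Lemma 2}}\label{sec:structure}

The plan is to write most frequencies of $h$ as sums of boundedly many primes, and then to apply \Cref{lem:pairing}.

\structure*

\begin{proof}
Put $\theta=\eps/2$, $\eps_1=\eps^2/20$ and $\Gamma=\Spec_\theta(\mu)$. The Fourier coefficients of $h$ outside $\Gamma$ have $\ell^2$ norm at most $\theta$. Give $\gamma\in\Gamma$ the \emph{mass} $\sigma(\gamma)=|\hat h(\gamma)|^2$, and discard those with mass below $1/(n|\Gamma|)$. The rest split into $O(\log n)$ \emph{levels}, on each of which $\sigma$ varies by a factor at most $2$. Let $N_U(\gamma)$ count the elements of $\gamma+U$ in the level of $\gamma$.

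\paragraph{Step 1: few collisions.} We find a fixed $\eta>0$, a small $L_0$, and a set $\Gamma_0$ missing mass at most $\eps_1$, such that
\begin{equation}\label{eq:coll}
\sum_{\gamma\in\Gamma_0}\sigma(\gamma)N_U(\gamma)\le L_0\qquad\text{whenever }\rk U\le n^\eta.
\end{equation}
First, there is a fixed $\eta'>0$ such that $\sigma\{N_U\ge n^\zeta\}<\eps_1$ whenever $\rk U\le n^{\eta'}$ and $\zeta>0$ is fixed. Otherwise, working downwards, we can choose any fixed number of counterexamples $(U_k,\eta_k,\zeta_k)$ with each $\eta_{k-1}$ much smaller than $\zeta_k$ and $\eta_k$. For any fixed $d$, after relabeling, the sets $\{N_{U_k}\ge n^{\zeta_k}\}$ for $k\le d$ share a subset $B_0$ of some level $\Gamma'$, with $|B_0|\ge n^{-o(1)}|\Gamma'|$.

Suppose that $B_{k-1}\subset B_0$ has size at least $n^{-\zeta_k/2}|\Gamma'|$. It meets at most $n^{-\zeta_k}|\Gamma'|$ cosets of $U_k$. Apply \eqref{eq:pos} within each coset, and \eqref{eq:poly} to the resulting differences. This gives $e_k$ outside the span of $e_1,\dots,e_{k-1}$ such that $B_k=B_{k-1}\cap(B_{k-1}-e_k)$ has size at least $n^{-O(\eta_k)}|B_{k-1}|$. In the end $\Gamma$ contains $2^d$ points in a coset of a subgroup of rank $d$, contradicting \eqref{eq:poly} for large $d$.

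Now let $U_*$ maximize $\sum_\gamma\sigma(\gamma)\log N_U(\gamma)-n^{-\eta'/2}\rk U$. Then $\rk U_*\le n^{\eta'}$. By underspill, for some small $L_*$ the set $\Gamma_0=\{N_{U_*}\le L_*\}$ misses mass at most $\eps_1$. If $\rk U\le n^\eta$, maximality shows that $N_U\ge2N_{U_*}$ on mass at most $n^{\eta-\eta'/2}$. Since $N_U\le n^{O(\eta)}$ everywhere, \eqref{eq:coll} follows for small $\eta$.

\paragraph{Step 2: blocks.} A \emph{$\zeta$-block of length $d$} is a set $B\subset\Gamma_0$ inside one level such that
\[
\sigma(B)\ge n^{-\zeta},\qquad B\subset P_1+\dots+P_d+U_B,\qquad\rk U_B\le n^\zeta,\qquad\prod_i|P_i|\le n^\zeta|B|,
\]
for some $P_i\subset\Gamma$ of size at least $n^{\eta/2}$. For $\zeta\le1$ the length is at most a fixed $d_0$. Any subset of $\Gamma_0$ inside a level, of mass at least $1/\log^2n$, is an $o(1)$-block of length $0$ or $1$. Indeed, if its size is below $n^{\eta/2}$, then its size is small by \eqref{eq:coll}.

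For $d=d_0,\dots,0$ in turn, let $m(\zeta)$ be the largest mass of a disjoint union of $\zeta$-blocks of length $d$ in what remains. By monotonicity and underspill, there are an infinitesimal $\zeta'$ and a fixed $\zeta''>0$ with $m(\zeta'')-m(\zeta')\le\eps_1/(d_0+1)$. Keep an optimal family of $\zeta'$-blocks. Extend it to a maximal family of $\zeta''$-blocks, and discard the added ones.

In total we keep a small number of disjoint $o(1)$-blocks, covering all but mass $3\eps_1$ of $\Gamma$. For some fixed $\zeta>0$, none of them contains a longer $\zeta$-block.

For a kept block, $|B|=n^{o(1)}\prod|P_i|$ by \eqref{eq:poly}. Fix a representation of each $\gamma\in B$. Let $P_i'$ consist of the $p\in P_i$ used by at least $|B|/(|P_i|\log n)$ elements of $B$. All but $o(1)$ of $B$ uses only such $p$, so $|P_i'|\ge n^{-o(1)}|P_i|$. Let $\mathcal P$ be the family of all sets $\pm P_i'$, and let $U_1$ be the span of all the $U_B$. Both are small.

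Each $p\in P_i'$ occurs with an $n^{-o(1)}$ fraction of the choices for the other summands. By Cauchy--Schwarz within each coset of $U$, collisions in $P'_i$ therefore produce collisions in $B$. So \eqref{eq:coll} gives a small $L$ with
\begin{equation}\label{eq:collP}
\#\{(p,p')\in P^2:p-p'\in U\}\le L|P|\qquad(P\in\mathcal P,\ U\supseteq U_1,\ \rk U\le n^\eta).
\end{equation}
Enlarge $L$ to exceed $\log n$ and all the small quantities above. Choose a small $t$ exceeding every fixed power of $L$.

\paragraph{Step 3: the summands are prime.} Let $U\supseteq U_1$ be small, and let $C$ define $U$, a kept block $B$, and its data. We claim that any $p\in P_1'$ of maximal dimension over $C$ is prime modulo $U$. By \eqref{eq:poly}, reduction modulo $U$ does not change the dimensions of elements of $\Gamma$.

Suppose $p\equiv u+v$ is a decomposition over a free extension $C'$. Choose $\gamma\in B$ of maximal dimension over $C'puv$ among the elements using $p$. Then $\gamma$ has maximal dimension in $B$ over $C'$, and its other summands $p_2,\dots,p_d$ are independent of each other and of $u,v$. Let $u_0$ be a copy of $u$ over $C'v$, and $v_0$ a copy of $v$ over $C'u$, independent of everything else. Add them to the parameters. Lift $u+v_0$ and $u_0+v$ to $q,q'\in\Gamma$. Then
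\[
\gamma\in q+q'+p_2+\dots+p_d+U'
\]
for a small definable $U'$, and the dimensions of the summands add up to that of $\gamma$.

Suppose $q$ has dimension less than $\eta$. Then $U'$ and a definable set containing $q$ span a subgroup $U''$ of rank at most $n^\eta$, and $N_{U''}(\gamma)\ge n^{\Omega(1)}$. By \eqref{eq:coll}, this holds for only an $n^{-\Omega(1)}$ fraction of $B$, contradicting the choice of $\gamma$. So $q$, and likewise $q'$, has dimension at least $\eta$. Definable sets of nearly minimal size around the summands now exhibit a $\zeta$-block of length $d+1$ inside $B$, for every fixed $\zeta>0$. This contradiction proves the claim.

\paragraph{Step 4: choosing $U$, $w$ and $F$.} For $U\supseteq U_1$ and $j\in\Z^D/U$, define
\[
w(j)=\sum_{P\in\mathcal P}\frac{|P\cap j|}{\sqrt{|P|}},\qquad\rho(\xi)=\sum_jw(j)w(\xi-j),\qquad\Psi(U)=\sum_jw(j)^2(1+b_U(j)).
\]
By \eqref{eq:collP}, $\Psi(U)\le L^{O(1)}$ whenever $\rk U\le n^\eta$. By \eqref{eq:pin}, adding a nonzero class $\xi$ to $U$ raises $\Psi$ by at least $\rho(\xi)+\sum_jw(j)^2\kappa_U(j,\xi)$. Starting from $U_1$, add classes as long as this exceeds $1/t$. The resulting $U$ is small, satisfies (c), and has $\rho(\xi)\le1/t$ for all $\xi\ne0$. Property (a) follows from \eqref{eq:poly}, as every $P\in\mathcal P$ has size at least $n^{\eta/3}$.

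Keep those $\gamma$ in the blocks whose summands lie in the sets $P_i'$ and, modulo $U$, are nonzero and distinct up to sign. By \eqref{eq:poly} this loses mass $o(1)$. Let $F$ be the real part of the sum of $\hat h(\gamma)\chi_\gamma$ over these $\gamma$. Then $\|h-F\|_2\le\eps$. Since $\sigma\le2/|B|$ on each block, (d) holds.

\paragraph{Step 5: counting relations.} Let $\mathcal A=\{\xi:\rho(\xi)\ge n^{-\eta/4}\}$. Adding any $n^{\eta/2}$ classes to $U$ keeps $\Psi\le L^{O(1)}$. Hence $|\mathcal A|<n^{\eta/2}$ and $\sum_{\xi\in\mathcal A}\rho(\xi)\le L^{O(1)}$.

Consider first the tuples in (b) that split into pairs with sums in $\mathcal A$. One of these sums is nonzero, and it is determined by the others. So such tuples contribute at most $L^{O(1)}/t$.

Suppose the remaining tuples contribute at least $1/t$. Then for some $P_1,\dots,P_k\in\mathcal P$, at least $n^{-o(1)}\prod_i|P_i|^{1/2}$ elements of $P_1\times\dots\times P_k$ reduce to such a tuple. Take one of maximal dimension, $(p_1,\dots,p_k)$, and apply \Cref{lem:pairing} with $U_0=U$. The inequality there must be an equality, and each $p_i$ must have maximal dimension in $P_i$. By Step 3 the $p_i$ are prime, so they split into pairs with algebraic sums.

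For such a pair, $|P_i|=n^{o(1)}|P_j|$, and $p_i$ keeps its dimension over the class $\xi$ of $p_i+p_j$. So $\xi$ has at least $n^{-o(1)}|P_i|$ representations, and $\rho(\xi)\ge n^{-o(1)}$. All the pair sums therefore lie in $\mathcal A$, contrary to the choice of the tuple. This proves (b).
\end{proof}

\end{document}
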